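\documentclass[11pt]{amsart}
\usepackage{a4wide,amsfonts,amssymb,amsmath,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{exam}[subsubsection]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
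\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\upH}{\textup{H}}
\newcommand{\BM}{\textup{BM}}
\newcommand{\Gr}{\textup{Gr}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ch}{\textup{ch}}
\newcommand{\wt}{\textup{wt}}
\newcommand{\indeg}{\textup{in}_{\deg}}
\newcommand{\inwt}{\textup{in}_{\wt}}
\newcommand{\Imap}{I^{\textup{map}}}
\newcommand{\Ieq}{I^{\textup{eq}}}
\newcommand{\Icoh}{I^{\textup{coh}}}
\newcommand{\tl}[1]{[\![#1]\!]}
\newcommand{\lr}[1]{(\!(#1)\!)}

\begin{document}

\title{The cohomology ring of higher rank Jacobian factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60, 14H20; Secondary 14D20, 55N91}
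\keywords{Torsion-free sheaves; affine Springer fibers; spaces of maps; Cherednik algebras}

\begin{abstract}
Let $C_{q/p}$ be the rational curve $x^q=y^p$, with $p$ and $q$ coprime. For every $N$ we determine the cohomology ring of the space of rank $N$ torsion-free modules on its singularity: it is the ring of functions on the tangent cone to the scheme of degree $N$ maps $\PP^1\to C_{q/p}$ at the totally ramified cover. The $\SL_N$-equivariant cohomology gives the tangent cones at all other covers, and these turn out to form a flat family. The case $N=1$ is a conjecture of Oblomkov and Yun, in the strengthened form recently proved by Maulik, Shen and Yin. Our proof is different from theirs and works in all ranks at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix coprime integers $p,q\ge 2$ and an integer $N\ge1$. Let $C_{q/p}$ be the curve $x^q=y^p$, completed by one smooth point. Oblomkov and Yun \cite{OY} discovered that the cohomology ring of the moduli space of \emph{rank one} sheaves on $C_{q/p}$ is governed by the scheme of \emph{degree one} maps $\PP^1\to C_{q/p}$. We show that sheaves of rank $N$ are governed in the same way by maps of degree $N$. Homology and cohomology have rational coefficients throughout.

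\subsubsection{Sheaves of rank $N$}
Put $O=\CC\tl{t}$, $K=\CC\lr{t}$ and $R=\CC\tl{t^p,t^q}$. A \emph{lattice} is a finitely generated $R$-submodule $\La\subset K^N$ that spans $K^N$. It is the same thing as a torsion-free sheaf of rank $N$ on $C_{q/p}$, trivialized away from the singular point. The \emph{Jacobian factor of rank $N$} is the ind-projective variety $X_N$ of lattices with the same volume as $O^N$. For $N=1$ it is homeomorphic to the compactified Jacobian $J_{q/p}$ of $C_{q/p}$. For $N>1$ it has infinite dimension.

The formal difference of $O^N$ and $\La$ is a virtual vector bundle $V$ of rank zero on $X_N$. We set
\[
\ka_k=k!\,\ch_k(V)\in \upH^{2k}(X_N),\qquad k\ge1 .
\]
Let $Q_r$ be the projective variety of $R$-submodules $\La\subset O^N$ of colength $r$. These varieties exhaust $X_N$, and on them $V$ is the vector bundle $O^N/\La$.

\begin{theorem}\label{th:gen}
The rings $\upH^*(Q_r)$, $r\ge0$, and $\upH^*(X_N)$ are generated by the classes $\ka_k$.
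\end{theorem}

\subsubsection{Maps of degree $N$}
Let $M_N$ be the $\QQ$-scheme of pairs of polynomials
\[
A(w)=w^{pN}+\sum_{i=2}^{pN}e_iw^{pN-i},\qquad B(w)=w^{qN}+\sum_{i=2}^{qN}f_iw^{qN-i}\qquad\text{with}\qquad A^q=B^p .
\]
Such a pair is a degree $N$ map $\PP^1\to C_{q/p}$, totally ramified at infinity and rigidified there. The coordinate ring $\cO_N=\bigoplus_j\cO_N[j]$ is graded, with $e_i$ and $f_i$ of weight $i$. Let $\fm$ be its homogeneous maximal ideal, which corresponds to the map $(w^{pN},w^{qN})$. Define $\phi_k\in\cO_N[k+1]$ by
\begin{equation}\label{phi}
\sum_{k\ge1}\phi_kw^{-k-1}=-\frac1p\log\frac{A(w)}{w^{pN}}=-\frac1q\log\frac{B(w)}{w^{qN}} .
\end{equation}
The following is our main theorem.

\begin{theorem}\label{th:main}
For every $N\ge1$ there is a ring isomorphism
\[
\upH^*(X_N)\cong \Gr_\fm\cO_N=\bigoplus_{\ell\ge0}\fm^\ell/\fm^{\ell+1}
\]
that sends $\ka_k$ to the class of $\phi_k$ in $\fm/\fm^2$. It identifies $\upH^{2i}(X_N)$ with $\bigoplus_\ell\Gr^\ell_\fm\cO_N[i+\ell]$.

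The same holds if $R$ is replaced, in the definition of $X_N$, by the ring of any plane branch with semigroup $\langle p,q\rangle$.
\end{theorem}

In particular $\upH^*(X_N)$ has a second grading, in which each $\ka_k$ has degree one. We call it the \emph{length}.

\begin{exam}\label{ex}
Take $(p,q,N)=(2,3,2)$ and write $A=(w^2+a)^2+\alpha w+\beta$. Expanding $A^{3/2}$ gives $\cO_2=\QQ[a,\alpha,\beta]/(\alpha\beta,\ \beta^2-a\alpha^2,\ \alpha^3)$. Hence
\[
\upH^*(X_2)=\QQ[\ka_1,\ka_2,\ka_3]/(\ka_2\ka_3,\ \ka_3^2,\ \ka_2^3).
\]
\end{exam}

\subsubsection{The other tangent cones}
Let $\ft=\{z\in\mathbb{A}^N\mid \sum z_a=0\}$, and let $\cB=\ft/S_N$ be the space of polynomials $D=\prod_a(w-z_a)$. The map $D\mapsto(D^p,D^q)$ identifies $\cB$ with the reduced scheme of $M_N$. On the other hand, the coordinate ring of $\cB$ is $S=\upH^*_{\SL_N}(\textup{pt})$, and $\SL_N$ acts on $X_N$.

Let $\fn\subset S\otimes\cO_N$ be the ideal of the graph of $\cB\to M_N$. It is generated by the elements $\phi_k-\phi_k(D)$. Put $\cT=\bigoplus_\ell\fn^\ell/\fn^{\ell+1}$.

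\begin{theorem}\label{th:equiv}
There is an isomorphism of $S$-algebras $\upH^*_{\SL_N}(X_N)\cong\cT$ that sends $\ka_k$ to the class of $\phi_k-\phi_k(D)$ in $\fn/\fn^2$. The algebra $\cT$ is free over $S$, and its fiber at $D\in\cB$ is the ring of functions on the tangent cone to $M_N$ at $(D^p,D^q)$.
\end{theorem}

The two theorems have consequences for each side separately. Put $c(u)=\sum_\ell\dim\Gr^\ell_\fm\cO_1\,u^\ell$.

\begin{cor}\label{c:maps}
At every geometric point of $M_N$, the Hilbert series of the tangent cone is $c(u)^N/(1-u)^{N-1}$. The ring $\upH^*(X_N)\cong\Gr_\fm\cO_N$ is the tensor product of $\QQ[\ka_1,\dots,\ka_{N-1}]$ with a ring of dimension $\bigl(\frac1{p+q}\binom{p+q}{p}\bigr)^N$. In particular it is Cohen--Macaulay.
\end{cor}

\begin{cor}\label{c:quot}
The part of $\upH^*(X_N)$ of length at most $r$ restricts isomorphically onto $\upH^*(Q_r)$. Thus $\upH^{2i}(Q_r)\cong\bigoplus_{\ell\le r}\Gr^\ell_\fm\cO_N[i+\ell]$.
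\end{cor}

\subsection{Relation with earlier work}
For $N=1$ our results are known. Theorem~\ref{th:gen} is then \cite[Theorem 1.1.2]{OY}. In \cite[Conjecture 1.1.7]{OY}, Theorem~\ref{th:main} was predicted to hold after passing to the associated graded of the perverse filtration. Maulik, Shen and Yin \cite{MSY} proved that conjecture and split the perverse filtration multiplicatively, using Fourier--Mukai transforms and deformation quantization. Corollary~\ref{c:quot} for $N=1$ follows from a theorem of Kivinen \cite{Kiv}, which we use in the proof of that corollary and nowhere else.

The proofs in \cite{OY,MSY} regard $J_{q/p}$ as the compactified Jacobian of an integral spectral curve, and \cite{OY} uses that $\cO_1$ is a complete intersection. Neither feature survives for $N>1$. The space $X_N$ is an affine Springer fiber for $\SL_{pN}$ of an element that is not regular, so its spectral curve is non-reduced. Already the ring $\cO_2$ of Example~\ref{ex} is not a complete intersection.

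Jacobian factors of higher rank were studied by Cherednik and Philipp \cite{CP} and by Huang and Jiang \cite{HJ}. Huang, Jiang and Oblomkov \cite{HJO} proved that $Q_r$ has a cell decomposition and computed its motive. Corollary~\ref{c:quot} identifies their generating function with the bigraded Hilbert series of $\Gr_\fm\cO_N$, up to a factor $1-u$. The ring $\cO_N$ appears in the work of Etingof, Gorsky and Losev \cite{EGL} as the spherical part of a rational Cherednik module with minimal support, and we use their theorem that it is Cohen--Macaulay.

If one allows $p=1$, then $X_N$ is the affine Grassmannian of $\SL_N$ and $M_N=\cB$. Theorem~\ref{th:equiv} then becomes the known identification of its equivariant cohomology with the functions on the tangent bundle of $\ft/S_N$; see \cite{BF}. Equivalently, it is the genus zero case of the theorem of Atiyah and Bott \cite{AB}. Theorem~\ref{th:equiv} extends this description to a singular curve.

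\subsection{The method}
In Section~\ref{s:gen} we prove Theorem~\ref{th:gen} without a Hitchin system. We combine the Pontryagin product, in the manner of \cite{Mit,Kiv}, with an Euler class. This reduces the question to the varieties of lattices between $R^N$ and $O^N$, which were also the main object of \cite{HJO}. We then observe that these varieties are closed unions of Bia{\l}ynicki-Birula strata in the moduli space of framed sheaves on $\PP^2$.

In Section~\ref{s:rel} we follow the plan of \cite{OY} and exhibit $\upH^*(X_N)$ and $\cO_N$ as the associated graded rings of two filtrations on one ring, the $\Gm$-equivariant cohomology of $X_N$.

In Section~\ref{s:fil} we compare the two filtrations by means of two difference operators. The first is a variant of an operator of Knop and Sahi \cite{KS}. It splits one filtration and preserves the other. The second generates, together with the $\ka_k$, a Lie algebra of Hamiltonian vector fields on a plane, and a limit of its elements gives the second grading. Lie algebras of this kind were introduced into the study of Jacobians by Polishchuk \cite{Pol} and used for Higgs bundles in \cite{HMMS}.

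Section~\ref{s:equiv} contains the proofs of Theorem~\ref{th:equiv} and of the corollaries. Section~\ref{s:conj} lists what we leave open.

\section{Geometry of $M_N$ and $X_N$}

We write $\Gamma=\langle p,q\rangle\subset\ZZ_{\ge0}$, $\delta=(p-1)(q-1)/2$ and $d=\frac1{p+q}\binom{p+q}p$. The coefficient of $w^j$ in a series $f$ is denoted by $[w^j]f$. Rational functions of $w$ are always expanded at $w=\infty$.

\subsection{The ring $P$}
Both sides of Theorem~\ref{th:main} will be quotients of the polynomial ring $P=\QQ[\ka_1,\ka_2,\dots]$. We give $\ka_k$ \emph{degree} $k$, \emph{length} $1$ and \emph{weight} $k+1$. The subspaces $P_{\deg\le i}$ and $P_{\wt\le j}$ are finite-dimensional. For an ideal $I\subset P$, let $\indeg I$ and $\inwt I$ be the ideals spanned by the components of highest degree, respectively of highest weight, of the elements of $I$.

\subsection{The space of maps}
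By \eqref{phi}, the map $\ka_k\mapsto\phi_k$ identifies $\cO_N$ with $P/\Imap$, where $\Imap$ is generated by the coefficients of the negative powers of $w$ in
\begin{equation}\label{Imap}
w^{pN}\exp\Bigl(-p\sum_k\ka_kw^{-k-1}\Bigr)\qquad\text{and}\qquad w^{qN}\exp\Bigl(-q\sum_k\ka_kw^{-k-1}\Bigr).
\end{equation}
This ideal is homogeneous for the weight. In a fixed weight, highest degree means lowest length. Therefore
\begin{equation}\label{cone}
\Gr_\fm\cO_N=P/\indeg\Imap .
\end{equation}

Over a field, $A^q=B^p$ forces $(A,B)=(D^p,D^q)$ for some $D=\prod(w-z_a)$, and then $\phi_k=\frac1{k+1}\sum_az_a^{k+1}$. So the reduced scheme of $M_N$ is $\cB$, and $\phi_1,\dots,\phi_{N-1}$ are coordinates on it. For $N=1$ the ring $\cO_1$ is Artinian of dimension $d$; see \cite[Section G]{FGS} or \cite[Proposition 2.2.1]{OY}.

\begin{lemma}\label{l:hensel}
Let $F\supset\QQ$ be a field, and let $D=\prod(w-z_a)\in\cB(F)$ have distinct roots in $F$. The completed local ring of $M_N\otimes F$ at $(D^p,D^q)$ is
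\[
F\tl{r_1,\dots,r_N}/(r_1+\dots+r_N)\otimes\cO_1^{\otimes N}.
\]
Modulo the square of its maximal ideal,
\begin{equation}\label{linear}
\sum_{k\ge1}\frac{\phi_k-\phi_k(D)}{w^{k+1}}\equiv\sum_{a=1}^N\Bigl(\frac{r_a}{w-z_a}+\sum_{j\ge1}\frac{\phi^{(a)}_j}{(w-z_a)^{j+1}}\Bigr),
\end{equation}
where $\phi_j^{(a)}$ is the element $\phi_j$ of the $a$-th copy of $\cO_1$.
\end{lemma}

\begin{proof}
Let $(A,B)$ be a deformation of $(D^p,D^q)$ over a local Artinian $F$-algebra. By Hensel's lemma, $A$ and $B$ factor uniquely into monic polynomials deforming $(w-z_a)^p$ and $(w-z_a)^q$. By uniqueness, $A^q=B^p$ holds if and only if it holds for each pair of factors. A single translation of $w$ then removes the subleading coefficients of both members of a pair. So we can write uniquely
\[
A=\prod_aA_a(w-z_a-r_a),\qquad B=\prod_aB_a(w-z_a-r_a),\qquad (A_a,B_a)\in M_1 ,
\]
and the subleading coefficients of $A$ and $B$ vanish exactly when $\sum r_a=0$. Taking logarithms gives \eqref{linear}.
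\end{proof}

\subsubsection{Cherednik modules}\label{sss:EGL}
Let $n=pN$ and $\QQ[\fh]=\QQ[\xi_1,\dots,\xi_n]/(\sum\xi_i)$. Put $A=\prod(w-\xi_i)$ and
\[
y_i=[w^{-1}]\,\frac{A^{q/p}}{w-\xi_i},\qquad L=\QQ[\fh]/(y_1,\dots,y_n).
\]
We use two of the main theorems of \cite{EGL}, stated in Section 1 of that paper. The first computes the homology of the Koszul--BGG complex. In degree zero it says that $L\otimes\CC$ is the irreducible module $L_{q/p}(\textup{triv})$ over the rational Cherednik algebra of $S_n$, which has minimal support. The second says that modules with minimal support are Cohen--Macaulay over $\CC[\fh]$.

\begin{prop}[after \cite{EGL}]\label{p:free}
The ring $\cO_N$ is a free module of rank $d^N$ over $S'=\QQ[\ka_1,\dots,\ka_{N-1}]$.
\end{prop}

\begin{proof}
Put $g_j=[w^{-1}]\,w^jA^{q/p}$ and $s_l=\sum_i\xi_i^l$. Since $B=A^{q/p}$, we have $\cO_N=\QQ[\fh]^{S_n}/(g_0,g_1,\dots)$. The invariants of the ideal $(y_1,\dots,y_n)$ are generated by the elements $\sum_i\xi_i^jy_i$. This element vanishes for $j=0$. For $j\ge1$, the identity
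\[
\sum_i\frac{\xi_i^j}{w-\xi_i}=w^j\frac{A'}{A}-\sum_{l=0}^{j-1}s_lw^{j-1-l}
\]
and integration by parts give
\[
\sum_i\xi_i^jy_i=-\Bigl(\frac{jp}q+n\Bigr)g_{j-1}-\sum_{l=1}^{j-1}s_lg_{j-1-l}.
\]
Hence $\cO_N=L^{S_n}$. This is a direct summand of $L$, so it is Cohen--Macaulay. The elements $\phi_1,\dots,\phi_{N-1}$ form a homogeneous system of parameters, so $\cO_N$ is free over $S'$. As $\cB\to\Spec S'$ is an isomorphism, the rank is the length of $\cO_N$ at the generic point of $\cB$. By Lemma~\ref{l:hensel} this is $d^N$.
\end{proof}

\subsection{The space of lattices}\label{ss:lattices}
Let $v_1,\dots,v_N$ be the standard basis of $K^N$. A point $\La\in Q_r$ contains $t^{pr}O^N$, so $Q_r$ is closed in a Grassmannian of $O^N/t^{pr}O^N$. The space $X_N$ is the increasing union of the projective varieties
\[
X_{\le j}=\{\La\in X_N\mid \La\subset t^{-j}O^N\}\cong Q_{jN},
\]
and its ordinary and equivariant cohomology rings are the degreewise inverse limits of theirs. On $X_{\le j}$ we put $V=[t^{-j}O^N/\La]-[t^{-j}O^N/O^N]$. A fixed element of $\GL_N(K)$ whose determinant has valuation $-r$ embeds $Q_r$ in $X_N$. This embedding changes $V$ only by trivial bundles, so it respects the classes $\ka_k$.

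The group $\Gm$ acts on $X_N$ by scaling $t$, and $\SL_N$ acts through $K^N$. Let $T\subset\SL_N$ be the diagonal torus. We normalize the equivariant parameters so that $t^iv_a$ has weight $i\ep+z_a$. The classes $\ka_k$ have evident equivariant lifts, which we denote by the same letters.

A \emph{$\Gamma$-module} is a nonempty subset $\sigma\subset\ZZ$, bounded below, with $\sigma+\Gamma\subset\sigma$. Its \emph{index} is $\#(\ZZ_{\ge0}\setminus\sigma)-\#(\sigma\setminus\ZZ_{\ge0})$. There are exactly $d$ modules of index zero \cite[\S2.3.3]{OY}. The fixed points of $\Gm\times T$ on $X_N$ correspond to tuples $(\sigma_1,\dots,\sigma_N)$ of total index zero. The lattice attached to a tuple is topologically spanned by the $t^iv_a$ with $i\in\sigma_a$.

\section{The cohomology ring of $X_N$: generators}\label{s:gen}

In this section $R=\CC\tl{x,y}\subset O$ may be any branch with semigroup $\Gamma$, where $x=t^p+\cdots$ and $y=t^q+\cdots$. Consider the subsets
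\[
Y_r=\{\La\in Q_r\mid R^N\subset\La\}\ \subset\ Q_r^\circ=\{\La\in Q_r\mid O\La=O^N\}\ \subset\ Q_r .
\]
The first is closed and the second is open.

\subsection{Lattices between $R^N$ and $O^N$}

\subsubsection{Framed sheaves}\label{sss:gieseker}
Let $\cM$ be the moduli space of framed torsion-free sheaves on $\PP^2$ of rank $N$ and second Chern class $k$. We recall the following facts from \cite[Section 3]{NY}. The variety $\cM$ is smooth, and the torus $\Gm^2\times\Gm^N$ acts on it with finitely many fixed points. There is a projective equivariant map $\cM\to\cM_0$ to an affine variety, which is contracted to a point by every cocharacter of $\Gm^2$ with two positive weights. The fiber $\mathcal L$ over that point is the variety of length $k$ quotients of $\CC[x,y]^N$ supported at the origin, and $\mathcal L\subset\cM$ is a homotopy equivalence.

By Kirwan surjectivity for quiver varieties \cite{MN}, the ring $\upH^*(\cM)=\upH^*(\mathcal L)$ is generated by the Chern classes of the tautological bundle. On $\mathcal L$ this bundle is the universal quotient.

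\begin{lemma}\label{l:Y}
The variety $Y_r$ depends only on $p,q,N,r$. Its cohomology is generated by the Chern classes of $V$.
\end{lemma}

\begin{proof}
The ring $R$ is Gorenstein with conductor $\fc=t^{2\delta}O$. Let $\eta$ generate its dualizing module. For the pairing $(f,g)\mapsto\Res fg\eta$ on $K$ we have $R^\perp=R$ and $O^\perp=\fc$. Hence $\La\mapsto\La^\perp$ identifies $Y_r$ with the variety of quotients of $(R/\fc)^N$ of length $k=N\delta-r$. The universal quotient is dual to $\La/R^N$, and $[\La/R^N]+[V]$ is trivial. So its Chern classes generate the same subring as those of $V$.

Give $x$ and $y$ the weights $p$ and $q$, and let $\fa_m\subset\CC[x,y]$ be the span of the monomials of weight at least $m$. As $2\delta<pq$, the monomials of weight less than $2\delta$ have distinct valuations in $O$, and these are all the elements of $\Gamma$ below $2\delta$. Thus $R/\fc=\CC[x,y]/\fa_{2\delta}$. So $Y_r$ is the closed subvariety of $\mathcal L$ consisting of the quotients killed by $\fa_{2\delta}$. This proves the first assertion.

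Let $s\in\Gm$ act on $\cM$ through the cocharacter $(p,q)$. The points that have a limit as $s\to\infty$ are those of $\mathcal L$. Each component $F$ of the fixed locus is smooth and projective, with a torus action having finitely many fixed points. So $F$ has no odd homology. By \cite{BB}, the set $\mathcal L_F$ of points with limit in $F$ is an affine space bundle over $F$. Since $\mathcal L$ is projective, the sets $\mathcal L_F$ can be ordered so that their initial unions are closed.

The limit of a quotient $E$ is the graded quotient $\bigoplus_m\fa_mE/\fa_{m+1}E$. We have $\fa_{2\delta}E=0$ if and only if this graded module vanishes in all weights $m\ge2\delta$. The dimensions of its graded pieces are constant on $F$. Therefore both $Y_r$ and $\mathcal L\setminus Y_r$ are unions of sets $\mathcal L_F$, and neither has odd Borel--Moore homology. The long exact sequence shows that $\upH_*(Y_r)\to\upH_*(\mathcal L)$ is injective. So $\upH^*(\mathcal L)\to\upH^*(Y_r)$ is surjective, and we conclude by \S\ref{sss:gieseker}.
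\end{proof}

\subsection{The Euler class}
The vectors $v_1,\dots,v_N$ define a section $v$ of the bundle $V^{\oplus N}$ on $Q_r$, whose zero locus is $Y_r$. Cap product with the pullback of the Thom class along $v$ is a map
\[
v^!:\upH^{\BM}_{i}(Q_r^\circ)\to\upH_{i-2Nr}(Y_r).
\]

\begin{lemma}\label{l:euler}
The map $v^!$ is an isomorphism.
\end{lemma}

\begin{proof}
Take $m>pr$, and let $U$ be the kernel of $\GL_N(O/t^m)\to\GL_N(\CC)$. It is an affine space and it acts on $Q_r^\circ$. On $U\times Q_r^\circ$ consider the section
\[
\widetilde v(g,\La)=(gv_1,\dots,gv_N)\bmod\La
\]
of $V^{\oplus N}$, and let $Z$ be its zero locus. For fixed $\La$ the map $g\mapsto\widetilde v(g,\La)$ is affine linear. It is surjective because $\La+tO^N=O^N$. So $Z\to Q_r^\circ$ is an affine space bundle, and the map $\alpha\mapsto\widetilde v^{\,!}([U]\times\alpha)$ is the pullback along this bundle. It is therefore an isomorphism $\upH^{\BM}_*(Q_r^\circ)\to\upH^{\BM}_*(Z)$.

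The map $(g,\La)\mapsto(g,g^{-1}\La)$ is an isomorphism $Z\to U\times Y_r$ over $U$. Hence cap product with the Thom class of the point $1\in U$ is an isomorphism $\upH_*^{\BM}(Z)\to\upH_*(Y_r)$. The two cap products commute, so the composite of our two isomorphisms is $v^!$.
\end{proof}

For a projective variety $Z$ without odd homology, write $b(Z)=\sum_i\dim\upH_{2i}(Z)\,\mathsf v^i$. The next lemma is the homological form of a decomposition used in \cite{HJ,HJO}.

\begin{lemma}\label{l:betti}
The variety $Q_r$ has no odd homology, the restriction $\upH_*(Q_r)\to\upH_*^{\BM}(Q_r^\circ)$ is surjective, and
\begin{equation}\label{betti}
\sum_rb(Q_r)\,u^r=\prod_{i=0}^{N-1}\frac1{1-u\mathsf v^i}\cdot\sum_r\mathsf v^{Nr}b(Y_r)\,u^r .
\end{equation}
\end{lemma}

\begin{proof}
The colength $j$ of $O\La$ in $O^N$ is upper semicontinuous on $Q_r$. On the locus where it is constant, $\La\mapsto O\La$ is a morphism to the variety of $O$-submodules of colength $j$. That variety is paved by the cells of the Hermite normal form. There is one cell for each $(k_1,\dots,k_N)\in\ZZ_{\ge0}^N$ with sum $j$, and its dimension is $\sum_a(a-1)k_a$. Over a cell the submodule has an $O$-basis that depends algebraically on the point. So the preimage of the cell is its product with $Q^\circ_{r-j}$.

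By Lemmas~\ref{l:Y} and~\ref{l:euler}, none of these pieces has odd Borel--Moore homology. Hence all the long exact sequences of the resulting filtration of $Q_r$ break into short ones. The three assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{th:gen}}
Direct sum of vector bundles makes
\[
\UU=\bigoplus_{r\ge0}\upH_*(B\GL_r)=\QQ[u_0,u_1,u_2,\dots]
\]
a polynomial ring, where $u_i\in\upH_{2i}(B\GL_1)$ is the class of $\PP^i$ with the bundle $\cO(1)$. The bundles $V$ define a map $\rho:\bigoplus_r\upH_*(Q_r)\to\UU$. The theorem for the $Q_r$ is equivalent to the injectivity of $\rho$.

We first show that the image of $\rho$ is stable under $u_0,\dots,u_{N-1}$. Fix a Hermitian metric on $\CC^N$. For a hyperplane $H\subset\CC^N$, let $g_H\in\GL_N(K)$ act by $1$ on $H$ and by $t$ on $H^\perp$. We get a continuous map
\begin{equation}\label{mu}
\mu:\PP^{N-1}\times Q_r\to Q_{r+1},\qquad (H,\La)\mapsto g_H\La .
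\end{equation}
The chain $g_H\La\subset g_HO^N\subset O^N$ shows that $\mu^*V$ is an extension of $\cO(1)=\CC^N/H$ by $V$. So $\rho\mu_*([\PP^i]\times\alpha)=u_i\,\rho(\alpha)$ for $i<N$.

Next, let $e:\UU\to\UU$ be given on $\upH_*(B\GL_r)$ by cap product with $c_r^N$. It is the ring homomorphism that sends $u_i$ to $u_{i-N}$ for $i\ge N$, and to $0$ for $i<N$. Since $c_r(V)^N$ is the Euler class of $V^{\oplus N}$, the map $e\rho$ is the composite
\[
\upH_*(Q_r)\longrightarrow\upH^{\BM}_*(Q_r^\circ)\xrightarrow{\ v^!\ }\upH_*(Y_r)\longrightarrow\upH_*(B\GL_r).
\]
The first arrow is surjective by Lemma~\ref{l:betti}, the second is bijective by Lemma~\ref{l:euler}, and the third is injective by Lemma~\ref{l:Y}.

Choose homogeneous classes $\alpha_\nu\in\bigoplus_r\upH_*(Q_r)$ that lift a basis of $\bigoplus_r\upH_*(Y_r)$. The elements $\rho(\alpha_\nu)$ are then linearly independent modulo $\ker e=(u_0,\dots,u_{N-1})$. As $\UU$ is a free graded module over $\QQ[u_0,\dots,u_{N-1}]$, they generate a free submodule. This submodule lies in the image of $\rho$, and its Hilbert series is the right side of \eqref{betti}. So in each bidegree the image of $\rho$ is as large as its source, and $\rho$ is injective.

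Finally, the groups $\upH^{2i}(X_{\le j})$ are compatible quotients of the degree $i$ part of $P$, which is finite-dimensional. They therefore stabilize as $j$ grows, and the theorem follows for $X_N$. \qed

\medskip
Let $\Icoh$ be the kernel of $P\to\upH^*(X_N)$. It is the intersection of the kernels of the maps $P\to\upH^*(Q_r)$.

\begin{cor}\label{c:indep}
The ideal $\Icoh$ is the same for all branches $R$ with semigroup $\Gamma$.
\end{cor}

\begin{proof}
Let $R_s$ be generated by $s^{-p}x(st)$ and $s^{-q}y(st)$. Then $R_1=R$, and $R_0$ is the monomial ring. The varieties $Q_r(R_s)$ are the fibers of a closed subvariety of the product of a Grassmannian with $\mathbb A^1$.

A class on the Grassmannian that vanishes on $Q_r(R_0)$ vanishes on a neighborhood of it. Hence it vanishes on $Q_r(R_s)$ for small $s\ne0$. The latter is a translate of $Q_r(R)$ under the connected group $\Gm$, so the class vanishes on $Q_r(R)$. By Theorem~\ref{th:gen} we obtain a surjection $\upH^*(Q_r(R_0))\to\upH^*(Q_r(R))$. The two sides have the same dimension by Lemma~\ref{l:Y} and \eqref{betti}.
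\end{proof}

From now on $R=\CC\tl{t^p,t^q}$.

\begin{cor}\label{c:eqgen}
Let $G$ be one of $\Gm$, $T$, $\Gm\times T$, $\SL_N$. The rings $\upH_G^*(X_{\le j})$ and $\upH^*_G(X_N)$ are free modules over $\upH^*_G(\textup{pt})$, and are generated as algebras over it by the $\ka_k$. Their quotients by the ideal generated by $\upH_G^{>0}(\textup{pt})$ are the ordinary cohomology rings.
\end{cor}

\begin{proof}
There is no odd cohomology, so the Leray spectral sequence over $BG$ degenerates. Now apply Theorem~\ref{th:gen} and the graded Nakayama lemma.
\end{proof}

\section{The cohomology ring of $X_N$: relations}\label{s:rel}

We describe $\upH^*_{\Gm}(X_N)$ by means of one inhomogeneous ideal $\Ieq\subset P$, and show that $\Icoh$ and $\Imap$ are two initial ideals of it.

\subsection{Configurations}
A \emph{configuration} is a multiset of complex numbers of the form
\[
\Sigma=(\sigma_1+z_1)\sqcup\dots\sqcup(\sigma_N+z_N),
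\]
where the $\sigma_a$ are $\Gamma$-modules and $z_a\in\CC$. Define numbers $\ka_k(\Sigma)$, $k\ge0$, by
\begin{equation}\label{kappaSigma}
\sum_{k\ge0}\ka_k(\Sigma)\frac{\theta^k}{k!}=\frac N{1-e^\theta}-\sum_{s\in\Sigma}e^{s\theta}.
\end{equation}
The right side converges for $\operatorname{Re}\theta<0$ and extends holomorphically to $\theta=0$. For fixed $\sigma_a$, each $\ka_k(\Sigma)$ is a polynomial in $z$ with leading term $\frac1{k+1}\sum z_a^{k+1}$. The number $\ka_0(\Sigma)$ is the sum of the $z_a$ and of the indices of the $\sigma_a$.

We call $\Sigma$ \emph{balanced} if $\ka_0(\Sigma)=0$, \emph{integral} if all $z_a$ are integers, and \emph{generic} if $z_a-z_b\notin\ZZ$ for $a\ne b$. Let
\[
\Ieq=\{f\in P\mid f(\Sigma)=0\text{ for all balanced }\Sigma\}.
\]
By Zariski density it is enough to test this condition on the integral balanced configurations, or on the generic ones. The integral ones come from the fixed points of $\Gm\times T$ on $X_N$.

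\begin{prop}\label{p:eq}
The map $f\mapsto\ep^if(\ka_1/\ep,\ka_2/\ep^2,\dots)$ is a surjection $P_{\deg\le i}\to\upH^{2i}_{\Gm}(X_N)$ with kernel $\Ieq\cap P_{\deg\le i}$. Consequently
\[
\Icoh=\indeg\Ieq .
\]
\end{prop}

\begin{proof}
Surjectivity is part of Corollary~\ref{c:eqgen}. The image of $f$ restricts to $\ep^if(\Sigma)$ at the fixed point with integral configuration $\Sigma$. So the kernel lies in $\Ieq$.

Conversely, let $f\in\Ieq\cap P_{\deg\le i}$. In $\upH^*_{\Gm\times T}(X_N)[\ep^{-1}]$ define elements $\ka_k'$ of degree zero by
\[
\sum_{k\ge1}\ka'_k\frac{\theta^k}{k!}=\sum_{k\ge1}\frac{\ka_k}{\ep^k}\frac{\theta^k}{k!}+\frac{N-\sum_ae^{\theta z_a/\ep}}{1-e^\theta}.
\]
At the fixed point $(\sigma_1,\dots,\sigma_N)$, the element $\ka_k'$ restricts to $\ka_k(\Sigma)$ for $\Sigma=\bigsqcup(\sigma_a+z_a/\ep)$. This configuration is balanced, so $f(\ka')$ vanishes at all fixed points. The equivariant cohomology of each $X_{\le j}$ is free, so the localization theorem gives $f(\ka')=0$. Setting $z=0$ shows that the image of $f$ in $\upH^*_{\Gm}(X_N)$ is killed by a power of $\ep$. It is therefore zero.

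The last assertion follows from $\upH^{2i}(X_N)=\upH_{\Gm}^{2i}(X_N)/\ep\upH^{2i-2}_{\Gm}(X_N)$.
\end{proof}

\subsection{Generators of $\Ieq$}
Define a series in $P\lr{w^{-1}}$ by
\begin{equation}\label{bfA}
\mathbf A(w)=\prod_{i=0}^{p-1}(w-i)^N\cdot\exp\Bigl(\sum_{k\ge1}\frac{\ka_k}{k!}\Bigl(-\frac{d}{dw}\Bigr)^k\log\Bigl(1-\frac pw\Bigr)\Bigr),
\end{equation}
and define $\mathbf B(w)$ in the same way with $q$ in place of $p$. For a balanced configuration $\Sigma$,
\begin{equation}\label{Avalue}
\mathbf A(w)(\Sigma)=\prod_{s\in\Sigma\setminus(\Sigma+p)}(w-s),
\end{equation}
where the difference is one of multisets. To see this, multiply \eqref{kappaSigma} by $e^{p\theta}-1$. Then apply the linear map $F(\theta)\mapsto F(-d/dw)\log w$, which takes $e^{s\theta}$ to $\log(w-s)$.

The next proposition extends the presentation of \cite[Theorem 1.1.3]{OY} to all ranks.

\begin{prop}\label{p:map}
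The ideal $\Ieq$ is generated by the coefficients of the negative powers of $w$ in $\mathbf A$ and $\mathbf B$, and
\[
\Imap=\inwt\Ieq .
\]
\end{prop}

\begin{proof}
By \eqref{Avalue} these coefficients lie in $\Ieq$. Give $w$ weight $1$. The parts of highest weight of $\mathbf A$ and $\mathbf B$ are then the two series \eqref{Imap}. Hence $\Imap\subset\inwt\Ieq$, and both assertions will follow once we know that this is an equality.

The inclusion shows that $P/\Ieq$ is finite over $S'=\QQ[\ka_1,\dots,\ka_{N-1}]$. We claim that its rank is at least $d^N$. For each of the $d^N$ tuples $(\sigma_a)$ of modules of index zero, $z\mapsto\bigsqcup(\sigma_a+z_a)$ defines a map $\ft\to\Spec P/\Ieq$. Its composite with the projection to $\Spec S'$ is finite of degree $N!$, because the leading terms of $\ka_1,\dots,\ka_{N-1}$ are basic invariants of $S_N$. A very general complex point of $\Spec S'$ therefore has $N!\,d^N$ preimages $(\sigma,z)$, and all of them give generic configurations. By \eqref{kappaSigma}, the numbers $\ka_k(\Sigma)$ determine $\Sigma$. Splitting a generic $\Sigma$ into classes modulo $\ZZ$ recovers the pairs $(\sigma_a,z_a)$ up to order. So the fiber of $\Spec P/\Ieq$ has at least $d^N$ points, and the claim follows.

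Choose $d^N$ elements of $P/\Ieq$ that are independent over $S'$, of weight at most $j_0$ say. Then for all $j$
\[
\dim\,(P/\inwt\Ieq)_{\wt\le j}=\dim P_{\wt\le j}/(\Ieq\cap P_{\wt\le j})\ge d^N\dim S'_{\wt\le j-j_0}.
\]
So $P/\inwt\Ieq$ has rank at least $d^N$ over $S'$. It is a quotient of $\cO_N$, which is free of rank $d^N$ by Proposition~\ref{p:free}. Hence it equals $\cO_N$.
\end{proof}

\section{Filtrations and gradings on cohomology}\label{s:fil}

By \eqref{cone} and Propositions~\ref{p:eq} and~\ref{p:map}, Theorem~\ref{th:main} amounts to the equality
\[
\indeg\Ieq=\indeg\inwt\Ieq .
\]
We show first that the operations $\indeg$ and $\inwt$ commute on $\Ieq$, and then that $\indeg\Ieq$ is homogeneous for the weight. The variable $w$ is given degree $1$ and weight $1$. We write
\[
\partial_k=\frac{\partial}{\partial\ka_k},\qquad \partial(w)=\sum_{k\ge1}w^k\partial_k,\qquad \mathsf d=\sum_{k\ge1}(k+1)\ka_k\partial_{k+1}.
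\]

\subsection{Two difference operators}

\subsubsection{Removing a generator}
Let $\Sigma$ be generic and balanced. Call $s\in\Sigma$ a \emph{generator} if neither $s-p$ nor $s-q$ lies in $\Sigma$. In that case $\Sigma\setminus\{s\}$ is a configuration with $\ka_0=1$. Its translate
\[
\Sigma_s=(\Sigma\setminus\{s\})-\tfrac1N
\]
is balanced. By \eqref{kappaSigma}, $f(\Sigma_s)=(\Theta_sf)(\Sigma)$ for all $f\in P$. Here $\Theta_w:P\to P[w]$ is the ring homomorphism
\begin{equation}\label{Theta}
\Theta_w\ka_k=\sum_{j=1}^k\binom kj\Bigl(-\frac1N\Bigr)^{k-j}(\ka_j+w^j)+\eta_k ,
\end{equation}
and the rational constants $\eta_k$ are given by $\sum_{k\ge1}\eta_k\theta^k/k!=e^{-\theta/N}+N(1-e^{-\theta/N})/(1-e^\theta)$.

\subsubsection{The operators}
Put
\[
\Xi(w)=\frac1{pq}\Bigl(1-\frac{\mathbf A(w-q)}{\mathbf A(w)}\Bigr)\in P\tl{w^{-1}},
\]
and define linear operators on $P$ by
\[
\sF f=[w^{-1}]\ \Xi(w)\,(\Theta_wf-f),\qquad \sH f=[w^{-2}]\ \Xi(w)\,(\Theta_wf-f).
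\]

\begin{lemma}\label{l:preserve}
The operators $\sF$ and $\sH$ preserve $\Ieq$.
\end{lemma}

\begin{proof}
Let $f\in\Ieq$, and evaluate at a generic balanced $\Sigma$. By \eqref{Avalue}, $\Xi$ becomes a rational function with simple poles. A pole $s$ is a root of $\mathbf A(w)$ and is not a root of $\mathbf A(w-q)$. The first condition says that $s\in\Sigma$ and $s-p\notin\Sigma$. It follows that $s-p-q\notin\Sigma$, and so the second condition says that $s-q\notin\Sigma$. Thus every pole is a generator.

The coefficient of $w^{-1}$ in the expansion of a rational function at infinity is the sum of its finite residues. Hence $(\sF f)(\Sigma)$ and $(\sH f)(\Sigma)$ are linear combinations of the numbers $f(\Sigma_s)-f(\Sigma)$, all of which vanish.
\end{proof}

\begin{lemma}\label{l:symbols}
\begin{enumerate}
\item If $f$ has weight at most $j$, then $\sH f-jf$ has weight less than $j$.
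\item The operator $\sH$ preserves $P_{\deg\le i}$.
\item The operator $\sF$ maps $P_{\deg\le i}$ to $P_{\deg\le i-1}$. Its component that lowers the degree by exactly one is
\[
\overline\sF=\beta\,\partial_1+\sum_{k\ge1}(k+1)\ka_k\,[w^{k+1}]\bigl(e^{\partial(w)}-1-\partial(w)\bigr)
\]
for some $\beta\in\QQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{bfA},
\[
\frac{\mathbf A(w-q)}{\mathbf A(w)}=\prod_{i=0}^{p-1}\Bigl(1-\frac q{w-i}\Bigr)^N\cdot\exp\Bigl(\sum_{k\ge1}\frac{\ka_k}{k!}\Bigl(-\frac d{dw}\Bigr)^k\log\frac{w(w-p-q)}{(w-p)(w-q)}\Bigr).
\]
The logarithm is $-pq\,w^{-2}+O(w^{-3})$. So for some $b\in\QQ$,
\begin{equation}\label{Xi}
\Xi=\frac Nw+\frac b{w^2}+\sum_{k\ge1}(k+1)\frac{\ka_k}{w^{k+2}}+\Xi',
\end{equation}
where every term of $\Xi'$ has degree at most $-3$ and weight at most $-2$.

(1) By \eqref{Theta}, $\Theta_wf-f$ equals $(\partial(w)-\frac1N\mathsf d)f$ plus terms of weight at most $j-2$. The series $\Xi$ has weight at most $-1$, and taking the coefficient of $w^{-2}$ raises the weight by $2$. So, modulo terms of weight less than $j$,
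\[
\sH f\equiv[w^{-2}]\Bigl(\frac Nw+\sum_k(k+1)\frac{\ka_k}{w^{k+2}}\Bigr)\Bigl(\partial(w)-\frac1N\mathsf d\Bigr)f=\sum_k(k+1)\ka_k\partial_kf\equiv jf .
\]

(2) Let $f\in P_{\deg\le i}$. Then $\Theta_wf-f$ is a polynomial in $w$ and the $\ka_k$ of degree at most $i$. So the term $N/w$ of \eqref{Xi} does not contribute to the coefficient of $w^{-2}$. All other terms of $\Xi$ have degree at most $-2$.

(3) Let $f\in P_{\deg\le i}$. The term $N/w$ contributes $N(\Theta_0f-f)$ to $\sF f$. By \eqref{Theta} this equals $(N\eta_1\partial_1-\mathsf d)f$ modulo $P_{\deg\le i-2}$. Next, $\Theta_wf$ equals $e^{\partial(w)}f$ plus terms of degree at most $i-1$. So the other terms of \eqref{Xi} contribute
\[
b\,\partial_1f+\sum_k(k+1)\ka_k\,[w^{k+1}]\bigl(e^{\partial(w)}-1\bigr)f
\]
modulo $P_{\deg\le i-2}$. Since $\mathsf d=\sum_k(k+1)\ka_k[w^{k+1}]\partial(w)$, we get the formula with $\beta=b+N\eta_1$.
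\end{proof}

\subsection{Comparison of the two filtrations}

\begin{prop}\label{p:commute}
We have $\inwt\indeg\Ieq=\indeg\inwt\Ieq$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:symbols}(1), $\sH$ is diagonalizable on $P_{\wt\le j}$ with eigenvalues among $0,\dots,j$. On this space the operator
\[
\pi_j=\prod_{j'=0}^{j-1}\frac{\sH-j'}{j-j'}
\]
is the projection onto the $j$-eigenspace along $P_{\wt<j}$. Define a linear automorphism $\Phi$ of $P$ by $\Phi g=\pi_jg$ for $g$ homogeneous of weight $j$. Then $\Phi-1$ lowers the weight.

By Lemma~\ref{l:preserve}, $\Ieq$ is the sum of its intersections with the eigenspaces of $\sH$. Hence $\Phi(\inwt\Ieq)=\Ieq$. By Lemma~\ref{l:symbols}(2), $\Phi$ preserves each finite-dimensional space $P_{\deg\le i}$, so it is bijective on it. Therefore $\Phi$ induces a degree-preserving automorphism $\overline\Phi$ of $P$, and
\[
\overline\Phi(\indeg\inwt\Ieq)=\indeg\Ieq .
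\]
The ideal $\indeg\inwt\Ieq$ is homogeneous for the weight, and $\overline\Phi-1$ lowers the weight. Applying $\inwt$ to both sides gives the result.
\end{proof}

\subsection{The second grading}

\subsubsection{Hamiltonian vector fields}
For $h\in\QQ[w]\tl{z}$ without terms of total order less than two, put
\[
\sD(h)=\sum_{k\ge1}\ka_k\,[w^k]\frac{d}{dw}h\bigl(w,\partial(w)\bigr).
\]
The operator $\sD(w^az^b)$ raises the degree by $a-1$ and kills all monomials of length less than $b$. So $\sD(h)$ is well defined on $P$. We have
\begin{equation}\label{Dvalues}
\sD(w^{j+1})=(j+1)\ka_j,\qquad \sD(wz)=\sum_k(k+1)\ka_k\partial_k,\qquad \sD(e^z-1-z)=\overline\sF-\beta\partial_1 .
\end{equation}
The operator in the middle acts by $j$ in weight $j$.

Each $\sD(h)$ has the form $\sum_k\ka_ka_k(\partial_1,\partial_2,\dots)$. Replace $\partial_k$ by a variable $z_k$, and put $z(w)=\sum z_kw^k$. The coefficients $a_k$ then define the vector field $\dot z(w)=\frac d{dw}h(w,z(w))$, and the commutator of two operators is given by the bracket of their vector fields. Writing $h_w$ and $h_z$ for partial derivatives, and $d/dw$ for the total derivative along $z(w)$, we have
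\[
h_z\frac{dg}{dw}-g_z\frac{dh}{dw}=h_zg_w-g_zh_w .
\]
It follows that
\begin{equation}\label{bracket}
[\sD(h),\sD(g)]=\sD(h_zg_w-g_zh_w).
\end{equation}

\begin{prop}\label{p:homog}
The ideal $\Icoh=\indeg\Ieq$ is homogeneous for the weight.
\end{prop}

\begin{proof}
By Lemmas~\ref{l:preserve} and~\ref{l:symbols}(3), $\overline\sF$ preserves $\Icoh$. So does multiplication by $\ka_j$. Hence so do the iterated commutators
\[
\mathsf E_j=\frac1{j!}\,(\operatorname{ad}\overline\sF)^j(\ka_j),\qquad j\ge1 .
\]
By \eqref{bracket}, the commutator with $\sD(e^z-1-z)$ sends $\sD(g)$ to $\sD((e^z-1)g_w)$. The commutator of any $\sD(g)$ with an operator with constant coefficients again has constant coefficients. By \eqref{Dvalues} we conclude that $\mathsf E_j-\sD(w(e^z-1)^j)$ has constant coefficients. This difference also preserves the degree, so it is a scalar.

Thus $\sD(w(e^z-1)^j)$ preserves $\Icoh$ for all $j\ge1$. Now
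\[
\sD(wz)=\sum_{j\ge1}\frac{(-1)^{j-1}}j\,\sD\bigl(w(e^z-1)^j\bigr),
\]
and only finitely many terms act nontrivially on a given polynomial. So $\sD(wz)$ preserves $\Icoh$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
By Propositions~\ref{p:homog}, \ref{p:eq}, \ref{p:commute} and~\ref{p:map}, in this order,
\[
\Icoh=\inwt\Icoh=\inwt\indeg\Ieq=\indeg\inwt\Ieq=\indeg\Imap .
\]
Theorem~\ref{th:gen} and \eqref{cone} now give the isomorphism. An element of length $\ell$ and degree $i$ has weight $i+\ell$, which gives the statement about gradings. The last assertion of the theorem is Corollary~\ref{c:indep}. \qed

\section{Equivariant cohomology and Quot schemes}\label{s:equiv}

\subsection{Proof of Theorem~\ref{th:equiv}}
By Corollary~\ref{c:eqgen} we have $\upH^*_{\SL_N}(X_N)=(S\otimes P)/\cJ$ for an ideal $\cJ$, and this ring is free over $S$. We compute $\cJ$ by localization.

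A lattice fixed by $T$ is a direct sum of $N$ lattices of rank one. So $X_N^T$ is a disjoint union of copies of $X_1^N$, one for each tuple of indices $(r_a)\in\ZZ^N$ with $\sum r_a=0$. On such a copy, the series $\sum_k\ka_kw^{-k-1}$ restricts to
\begin{equation}\label{restrict}
\sum_{a=1}^N\Bigl(\frac{r_a}{w-z_a}+\sum_{j\ge1}\frac{\ka_j^{(a)}}{(w-z_a)^{j+1}}\Bigr).
\end{equation}
Restriction to $X_N^T$ is injective, and the integer tuples are Zariski dense in the hyperplane $\sum r_a=0$. Let $F=\QQ(\ft)$, and regard the $r_a$ as variables. Then $\cJ$ is the kernel of the homomorphism
\[
S\otimes P\to F[r_1,\dots,r_N]/(r_1+\dots+r_N)\otimes\upH^*(X_1)^{\otimes N}
\]
defined by \eqref{restrict}.

By Theorem~\ref{th:main} for $N=1$ and Lemma~\ref{l:hensel}, the target is the associated graded ring of the local ring of $M_N\otimes F$ at the generic cover $D=\prod(w-z_a)$. In other words it is $\cT\otimes_SF$. Comparing \eqref{restrict} with \eqref{linear}, we see that $\ka_k$ goes to the class of $\phi_k-\phi_k(D)$. Therefore
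\begin{equation}\label{image}
\upH^*_{\SL_N}(X_N)=\textup{image}\,(\cT\to\cT\otimes_SF).
\end{equation}

In particular $\upH_{\SL_N}^*(X_N)$ is graded by length. Its part of length $\ell$ is a graded direct summand of a free $S$-module, so it is free. The generic fiber of this part is the degree $\ell$ piece of the tangent cone ring at the generic cover. By Theorem~\ref{th:main}, its fiber at the origin is $\Gr_\fm^\ell\cO_N$. So the tangent cones at these two points have the same Hilbert function.

The finitely generated graded $S$-module $(S\otimes\cO_N)/\fn^\ell$ has as its fiber at $D$ the quotient of the local ring of $M_N$ at $(D^p,D^q)$ by the $\ell$-th power of the maximal ideal. We have just shown that its fiber at the origin has dimension equal to its rank. So it is free, for every $\ell$. It follows that $\fn^\ell/\fn^{\ell+1}$ is free, and that its fibers are the graded pieces of the tangent cone rings. In particular $\cT$ has no $S$-torsion, and \eqref{image} gives $\upH^*_{\SL_N}(X_N)=\cT$. \qed

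\subsection{Proof of Corollary~\ref{c:maps}}
By Theorem~\ref{th:equiv} the Hilbert series of the tangent cone is constant on $\cB$. By Lemma~\ref{l:hensel} its generic value is $c(u)^N/(1-u)^{N-1}$.

The map \eqref{mu} pulls $\ka_k$ back to $\ka_k+h^k$, where $h$ is the hyperplane class of $\PP^{N-1}$. So $\Icoh\otimes\QQ[h]/(h^N)$ is stable under the unipotent operator $e^{\partial(h)}$, and hence under its logarithm. Thus $\Icoh$ is stable under $\partial_1,\dots,\partial_{N-1}$. It is therefore generated by polynomials in the $\ka_k$ with $k\ge N$. This gives the tensor decomposition. By the first assertion the second factor has dimension $c(1)^N=d^N$. \qed

\subsection{Proof of Corollary~\ref{c:quot}}
The products of at most $r$ power sums form a basis of the symmetric polynomials in $r$ variables. By Theorem~\ref{th:gen}, the restriction map in the corollary is therefore surjective. It remains to compare dimensions.

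Let $N=1$. Kivinen proves that restriction to $\upH^{2i}(Q_r)$ is bijective on the part of $\upH^{2i}(J_{q/p})$ of perversity at most $i+r$ \cite[Theorem 1.1]{Kiv}. That part contains the monomials of degree $i$ and length at most $r$; see \cite[Section 2.2]{Kiv}. So the corollary holds for $N=1$, and in that case $\sum_r\chi(Q_r)u^r=c(u)/(1-u)$.

For general $N$, passing to the fixed points of $T$ gives
\[
\sum_r\dim\upH^*(Q_r)\,u^r=\sum_r\chi(Q_r)\,u^r=\frac{c(u)^N}{(1-u)^N}.
\]
By Corollary~\ref{c:maps}, the coefficient of $u^r$ on the right is the dimension of the part of $\upH^*(X_N)$ of length at most $r$. \qed

\section{Further questions}\label{s:conj}

\subsection{Flags}
We have not treated the affine flag variety. Let $\widetilde X_N$ be the space of complete chains of lattices $t^p\La=\La_0\subset\La_1\subset\dots\subset\La_{pN}=\La$ with $\La\in X_N$. The Cherednik module $L$ of \S\ref{sss:EGL} is an algebra over $\cO_N=L^{S_{pN}}$.

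\begin{conj}
There is a ring isomorphism $\upH^*(\widetilde X_N)\cong\bigoplus_\ell\fm^\ell L/\fm^{\ell+1}L$ that extends the isomorphism of Theorem~\ref{th:main} and sends $c_1(\La_i/\La_{i-1})$ to the class of $\xi_i$ in $L/\fm L$.
\end{conj}

\subsection{Perversity and other singularities}
For $N=1$ the weight grading splits the perverse filtration. For $N>1$ we have constructed the grading, but we do not know a map whose perverse filtration it splits. Finally, Lemma~\ref{l:Y} uses that the conductor is cut out by a single weight, and Sections~\ref{s:rel} and~\ref{s:fil} use the action of $\Gm$. So our results do not cover branches with several Puiseux pairs, and they do not settle the inequality that \cite[Section 7.2]{OY} proposes for the space of maps to an arbitrary planar curve.

\end{document}
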